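\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tnh}{th}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\f}{\frac}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\oP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\ent}{\mathcal{H}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\asat}{\alpha_\star}
\newcommand{\eps}{\epsilon}

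\title{Capacity and entropy of the Ising perceptron at every margin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Ising perceptron with margin $\kappa$ is the set of vertices of $\{-1,+1\}^N$ lying in $M$ random half-spaces. We prove the conjecture of Krauth and M\'ezard (1989) for every $\kappa\in\R$: the capacity converges in probability to the predicted constant $\asat(\kappa)$, and at every density below $\asat(\kappa)$ the number of solutions grows at the replica-symmetric exponential rate. The disorder may be any subgaussian law, and the half-line $[\kappa,\infty)$ may be replaced by any interval. For half-spaces, the capacity was previously known only at $\kappa=0$, by a computer-assisted proof, and the growth rate only at small densities. We start from the recently established variational formula for the free energy at positive temperature. We show that, near the hard constraint, positive entropy forces its minimizer to be replica symmetric. No computer assistance is needed.
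\end{abstract}

\maketitle

\section{Introduction}

\noindent Let $(g_{\mu,i})_{\mu,i\ge1}$ be i.i.d.\ random variables of mean zero and variance one. We assume that they are \emph{subgaussian}: for some finite $C$ we have $\E\exp(\lambda g_{1,1})\le\exp(C\lambda^2)$ for all $\lambda\in\R$. Gaussian and Bernoulli disorder are both included. The partition function of the \emph{Ising perceptron} with activation $U:\R\to[0,\infty)$ is
\begin{equation}\label{e:Z}
Z_{M,N}(U)\equiv\sum_{J\in\{-1,+1\}^N}\prod_{\mu=1}^M U\bigg(\sum_{i=1}^N\f{g_{\mu,i}J_i}{N^{1/2}}\bigg)\,.
\end{equation}
For $U=\one_{[\kappa,\infty)}$ it counts the vertices of the cube lying in $M$ random half-spaces, and we write $M_N(\kappa)$ for the last $M$ at which this count is positive. Building on Gardner and Derrida \cite{GD}, Krauth and M\'ezard \cite{KM} predicted that $N^{-1}\ln Z_{\lfloor N\alpha\rfloor,N}$ converges to an explicit ``replica-symmetric'' expression as long as that expression is positive, and that $M_N(\kappa)/N$ converges to its root $\asat(\kappa)$.

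Work on the \emph{capacity} has centered on $\kappa=0$, where $\asat\doteq0.833$. The first bounds are in \cite{KR,Tal99}. Ding and Sun \cite{DS} showed, under a numerical condition, that $M_N(0)\ge N\alpha$ with positive probability for each $\alpha<\asat$. The sharp threshold and universality theorems of Xu \cite{Xu} and Nakajima and Sun \cite{NS} raise this to high probability. Huang \cite{Huang} proved the matching upper bound under a second numerical condition, and Shmalo \cite{Shmalo} has given a computer-assisted verification of both conditions. The formula for the \emph{entropy} $N^{-1}\ln Z$ is known for small $\alpha$ \cite{TalBook,BNSX}. To our knowledge the capacity has remained open for every $\kappa\ne0$, and the entropy up to capacity for every $\kappa$, zero included. We settle both questions:

\begin{thm}\label{t:main}
Consider the Ising perceptron at any margin $\kappa\in\R$, under any subgaussian disorder. Then
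\[\f{M_N(\kappa)}{N}\longrightarrow\asat\,,\qquad
\f1N\ln Z_{\lfloor N\alpha\rfloor,N}(\one_{[\kappa,\infty)})\longrightarrow\GG_\star(\alpha)\quad\text{for all }0<\alpha<\asat\,,\]
in probability as $N\uparrow\infty$. Here $\asat$ and $\GG_\star$ are the Krauth--M\'ezard predictions, given by \eqref{e:asat} with $I=[\kappa,\infty)$.
\end{thm}

\noindent We define these quantities for a more general constraint. Throughout, $I\ne\R$ is a closed interval with nonempty interior, bounded or not, and $z$ is a standard gaussian random variable. For $\one_I\le U\le1$ and $0\le t<1$ let
\[L_U(t,x)\equiv\ln\E U\big(x+(1-t)^{1/2}z\big)\,.\]
On a function of time and space, primes always denote space derivatives. For $q\in[0,1)$ and $\psi\ge0$ let
\[P(\psi)\equiv\E\tnh(\psi^{1/2}z)^2\,,\quad
R_U(q,\alpha)\equiv\alpha\E L_U'(q,q^{1/2}z)^2\,,\quad
V_U(q)\equiv\E L_U(q,q^{1/2}z)\,.\]
We call $(q,\psi)$ a \emph{fixed point} for $(\alpha,U)$ if $q=P(\psi)$ and $\psi=R_U(q,\alpha)$. When $U=\one_I$ we drop the subscript. Let
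\begin{align*}
\GG(\alpha,q,\psi)&\equiv-\f{\psi(1-q)}2+\E\ln(2\ch(\psi^{1/2}z))+\alpha V(q)\,,\\
S(q)&\equiv\sup_{\psi\ge0}\bigg\{-\f{\psi(1-q)}2+\E\ln(2\ch(\psi^{1/2}z))\bigg\}\,,
\end{align*}
and finally
\begin{equation}\label{e:asat}
\GG_\star(\alpha)\equiv\inf_{0\le q<1}\big\{S(q)+\alpha V(q)\big\}\,,\qquad
\asat\equiv\inf_{0\le q<1}\f{S(q)}{-V(q)}\,.
\end{equation}
The next statement, proved in Section~\ref{s:conclusion}, matches \eqref{e:asat} with the customary definition by fixed points.

\begin{ppn}\label{p:gardner}
We have $0<\asat<\infty$. For each $\alpha\in(0,\asat]$ there is exactly one fixed point $(q_\star,\psi_\star)$ for $(\alpha,\one_I)$, and $\GG_\star(\alpha)=\GG(\alpha,q_\star,\psi_\star)$. The function $\GG_\star$ is strictly decreasing on $(0,\asat]$, and $\GG_\star(\asat)=0$. For $\alpha>\asat$, every fixed point has $\GG(\alpha,q,\psi)<0$.
\end{ppn}

\noindent In particular, for $I=[0,\infty)$ our $\asat$ is the constant of \cite{DS}. For half-lines with $\kappa\ge0$, uniqueness of the fixed point was proved earlier by Nakajima \cite{Nak}. We obtain Theorem~\ref{t:main} from the following:

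\begin{thm}\label{t:interval}
Let $I$ be any interval as above, let the disorder be subgaussian, and let $Z\equiv Z_{\lfloor N\alpha\rfloor,N}(\one_I)$. If $0<\alpha<\asat$, then $N^{-1}\ln Z\to\GG_\star(\alpha)>0$ in probability. If $\alpha>\asat$, then $\oP(Z=0)\to1$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:main} assuming Theorem~\ref{t:interval}]
Take $I=[\kappa,\infty)$. The second limit is part of Theorem~\ref{t:interval}. The event $M_N(\kappa)\ge\lfloor N\alpha\rfloor$ is the event $Z>0$, whose probability tends to one for $\alpha<\asat$ and to zero for $\alpha>\asat$.
\end{proof}

\noindent For symmetric intervals the fixed point is $(0,0)$, and Theorem~\ref{t:interval} recovers the entropy and threshold known from \cite{APZ,PX,ALS}. The proof also gives the replica-symmetric formula at all sufficiently low temperatures, complementing Talagrand's high-temperature theorem \cite{Tal00}. We make no claim about intermediate temperatures.

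\begin{cor}\label{c:lowtemp}
Let $U_\beta(x)\equiv\exp(-\beta\one\{x\notin I\})$ and $0<\alpha<\asat$. For all sufficiently large $\beta$, the free energy $N^{-1}\ln Z_{\lfloor N\alpha\rfloor,N}(U_\beta)$ converges in probability to $\inf_{q<1}\{S(q)+\alpha V_{U_\beta}(q)\}$.
\end{cor}

\begin{rmk}
Besides textbook facts, we use three results without proof. The first is the variational formula for the free energy when $\ln U$ is bounded, from a preprint of OpenAI \cite{OAI}; for related formulas see Chen and Mourrat \cite{CM} and the work of Fu and Sohn discussed there. The second is a concavity theorem from a preprint of Chen, Issa, and Mourrat \cite{CIM}. The third is an estimate of Nakajima and Sun \cite{NS} on adding one constraint. They are stated as Theorems~\ref{t:formula}, \ref{t:concave}, and \ref{t:addone}. The formula of \cite{OAI} is an infimum over all overlap distributions, and our contribution is to solve this variational problem. We use none of the results of \cite{DS,Huang,Shmalo}.
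\end{rmk}

\noindent Section~\ref{s:formula} sets up the variational problem and outlines the argument, which is carried out in Sections~\ref{s:min}--\ref{s:conclusion}. Three one-dimensional inequalities are deferred to Section~\ref{s:special}.

\section{Variational formula and fixed points}\label{s:formula}

\subsection{The Parisi equation}
A \emph{path} is a bounded nondecreasing function $(0,1)\to[0,\infty)$, up to equality almost everywhere. Integrals of paths are over $(0,1)$, and $\|\cdot\|$ is the $L^1$ norm. We identify a number with the corresponding constant path. Given a path $\bq$ with values in $[0,T]$, let $\zeta$ be its law under Lebesgue measure and write $\zeta(t)\equiv\zeta([0,t])$. For two paths we have $\|\tilde\bq-\bq\|=\int_0^T|\tilde\zeta(t)-\zeta(t)|\,dt$.

Let $g$ be smooth, with bounded derivatives of every positive order, and let $B$ be a Brownian motion. Consider
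\begin{equation}\label{e:pde}
\partial_t\Phi+\tfrac12\big(\Phi''+\zeta(t)(\Phi')^2\big)=0\,,\quad\Phi(T,\cdot)=g\,;\qquad
dX_t=\zeta(t)\Phi'(t,X_t)\,dt+dB_t\,,\quad X_0=0\,.
\end{equation}
For step paths, $\Phi$ is given by the usual recursion of gaussian integrals. For other paths it is defined by continuity. Let $\Gamma(t)\equiv\E\Phi'(t,X_t)^2$. The following facts are standard (cf.\ \cite{AC,JT}), and we recall their proof.

\begin{lem}\label{l:pde}
With constants depending only on $g$, $T$, and the order of differentiation:
\begin{enumerate}[a.]
\item\label{l:pde.a} The space derivatives of $\Phi$ of positive order are bounded, and $|\Phi'|\le\sup|g'|$. Along $X$ we have $d\Phi'=\Phi''dB$ and $d\Phi''=-\zeta(\Phi'')^2dt+\Phi'''dB$. In particular $\Gamma'(t)=\E\Phi''(t,X_t)^2$. The map $\bq\mapsto\Gamma$ is Lipschitz into $C^1([0,T])$.
\item\label{l:pde.b} Let $\Xi(r)\equiv\int_0^r\Gamma$. Replacing $\bq$ by $\tilde\bq$ changes $\Phi(0,0)$ by $-\f12\int\{\Xi(\tilde\bq)-\Xi(\bq)\}+O(\|\tilde\bq-\bq\|^2)$.
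\item\label{l:pde.c} For $\phi\in C_c^\infty(\R)$, replacing $g$ by $g+\eps\phi$ changes $\Phi(0,0)$ by $\eps\E\phi(X_T)+O_\phi(\eps^2)$ as $\eps\to0$.
\item\label{l:pde.d} Writing $\gamma\equiv\E[g''(X_T)+g'(X_T)^2]$, we have
\[\Phi''(0,0)=\gamma-\int\Gamma(\bq)\,,\quad
\E X_T=\E g'(X_T)\int(T-\bq)\,,\quad
\E[X_Tg'(X_T)]=T\gamma-\int\bq\,\Gamma(\bq)\,.\]
\end{enumerate}
\end{lem}

\begin{proof}
It is enough to treat step paths, with uniform constants. The two differentials are It\^o's formula, and the bound on $\Phi'$ is the maximum principle. For $k\ge2$, Duhamel's formula gives
\[\|\Phi^{(k)}(t)\|_\infty\le\|g^{(k)}\|_\infty+\int_t^T(r-t)^{-1/2}\big\|\partial_x^{k-1}[\Phi'(r)^2]\big\|_\infty\,dr\,.\]
By induction the last norm is at most $C(1+\|\Phi^{(k)}(r)\|_\infty)$, so the singular Gronwall inequality bounds $\Phi^{(k)}$. Let $\tilde\Phi$ correspond to $(\tilde\bq,g+\eps\phi)$. The difference $\delta\equiv\tilde\Phi-\Phi$ solves
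\begin{equation}\label{e:diff}
\partial_t\delta+\tfrac12\delta''+\zeta\Phi'\delta'=-\tfrac12(\tilde\zeta-\zeta)(\tilde\Phi')^2-\tfrac12\zeta(\delta')^2\,,\qquad\delta(T,\cdot)=\eps\phi\,.
\end{equation}
Moving the last term to the left gives a linear equation with drift $\zeta(\Phi'+\tilde\Phi')/2$. Differentiating it and applying the maximum principle, we find that $\delta$ and each of its space derivatives are $O(\|\tilde\bq-\bq\|+|\eps|)$. By Gronwall's inequality so is $\tilde X-X$, which completes part~\ref{l:pde.a}. Parts~\ref{l:pde.b} and~\ref{l:pde.c} follow by integrating \eqref{e:diff} along $X$.

For part~\ref{l:pde.d}, we have $\E\Phi'(t,X_t)=\E g'(X_T)$ and $\E\Phi''(t,X_t)=\E g''(X_T)+\int_t^T\zeta\Gamma'$. Therefore
\[\E[X_Tg'(X_T)]=\int_0^T\big\{\zeta(t)\Gamma(t)+\E\Phi''(t,X_t)\big\}\,dt=T\,\E g''(X_T)+\int_0^T\zeta(t)(t\Gamma(t))'\,dt\,.\]
All three identities now follow from $\int_0^T\zeta F'=F(T)-\int F(\bq)$.
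\end{proof}

\subsection{The formula}
We use \eqref{e:pde} twice, once for the constraints and once for the spins.

For the constraints, let $U=e^f$ with $f'\in C_c^\infty(\R)$. Take $T=1$, $g=f$, and a path $\bq\le1$. Define
\[V_U(\bq)\equiv\Phi(0,0)\,,\qquad R_{\bq}(t)\equiv\alpha\Gamma(t)\,.\]
We call $U$ \emph{soft} if, for some $\beta>0$, we have $-\beta\le f\le0$, with $f=0$ on $I$ and $f=-\beta$ at distance at least one from $I$. For soft $U$ and $\alpha>0$, the function $R_{\bq}$ is strictly increasing. Indeed, for $0<t<1$ we have $\E f(x+(1-t)^{1/2}z)\le\Phi(t,x)\le L_U(t,x)$. So $\Phi(t,\cdot)$ exceeds $-\beta$ but tends to $-\beta$ far from $I$, and it is not affine. Since $X_t$ has full support, $\Gamma'(t)>0$.

For the spins, take any path $\bh$, any $T\ge\sup\bh$, and $g=\ln(2\ch)-T/2$. In this case we write $\Psi,Y,P_{\bh}$ in place of $\Phi,X,\Gamma$. These do not depend on $T$, because $\Psi(s,y)=\ln(2\ch y)-s/2$ for $s\ge\sup\bh$. Define
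\[\ell(\bh)\equiv\Psi(0,0)\,,\qquad
S(\bq)\equiv\sup_{\bh}\bigg\{\ell(\bh)+\f12\int\bh\bq\bigg\}\,,\qquad
\PP(\alpha,U)\equiv\inf_{\bq\le1}\big\{S(\bq)+\alpha V_U(\bq)\big\}\,.\]
By continuity, the supremum may be restricted to step paths. The functional $S$ is convex and lower semicontinuous, and the paths $\bq\le1$ form a compact subset of $L^1$, so the infimum is attained. We refer to a path attaining it as a \emph{minimizer}.

\begin{thm}[\cite{OAI}]\label{t:formula}
Under gaussian disorder, for $\alpha>0$ and $U=e^f$ with $f'\in C_c^\infty(\R)$, we have
\[\lim_{N\uparrow\infty}N^{-1}\E\ln Z_{\lfloor N\alpha\rfloor,N}(U)=\PP(\alpha,U)\,.\]
\end{thm}

\noindent This is a special case of the main theorem of \cite{OAI}, whose normalization differs from ours by the constant $\ln2$.

\begin{thm}[{\cite[Proposition~2.2]{CIM}}]\label{t:concave}
The functional $\ell$ is concave on the cone of paths.
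\end{thm}

\noindent A proof in the present normalization is in \cite[Section~3]{OAI}, which also records a proof by Ho. By Lemma~\ref{l:pde}\ref{l:pde.b} the gradient of $\ell$ at $\bh$ is $-\f12P_{\bh}(\bh)$. Concavity therefore gives
\begin{equation}\label{e:dual}
S(\bp)=\ell(\bh)+\f12\int\bh\bp\qquad\text{for }\bp=P_{\bh}(\bh)\,.
\end{equation}
For constant paths we have $P_\psi(\psi)=P(\psi)$ and $R_q(q)=R_U(q,\alpha)$. By \eqref{e:dual}, the functional $S$ agrees on constants $q<1$ with the function of the introduction, and the same is clear for $V_U$. Also $S(1)=\infty$.

\subsection{Fixed points and stability}
Let $\one_I\le U\le1$, and reweight the law of $z$ by $U(x+(1-t)^{1/2}z)$. The resulting probability measure has
\begin{equation}\label{e:cumulants}
\text{mean }(1-t)^{1/2}L_U'(t,x)\,,\qquad\text{variance }1+(1-t)L_U''(t,x)\,,
\end{equation}
and $k$-th cumulant $(1-t)^{k/2}L_U^{(k)}(t,x)$ for $k\ge3$. Its density relative to the gaussian is at most $e^{-L_U}$, and $0\le-L_U\le C(1+x^2)/(1-t)$. Consequently, for $k\ge1$ and $\eta>0$,
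\begin{equation}\label{e:poly}
|L_U^{(k)}(t,x)|\le C_{k,\eta}(1+|x|)^k\qquad\text{uniformly over $U$ and $t\le1-\eta$.}
\end{equation}
These bounds justify all differentiations below. Since $\partial_tL_U=-\f12(L_U''+(L_U')^2)$, gaussian integration by parts gives
\begin{equation}\label{e:rs.deriv}
2\f{d}{dq}\big\{S(q)+\alpha V_U(q)\big\}=P^{-1}(q)-R_U(q,\alpha)\,.
\end{equation}
Thus fixed points correspond to critical points of $S+\alpha V_U$ on $[0,1)$. Every local minimum is critical, even one at $q=0$, because there \eqref{e:rs.deriv} is nonpositive. At a fixed point for $\one_I$ we have $\GG(\alpha,q,\psi)=S(q)+\alpha V(q)$.

From $\ln(2\ch y)\ge|y|$ we get $S(q)\ge1/(\pi(1-q))$, while $0<-V(q)\le C/(1-q)$. Hence $0<\asat<\infty$, and for $\alpha<\asat$ we have
\begin{equation}\label{e:coercive}
S(q)+\alpha V_U(q)\ge S(q)+\alpha V(q)\ge\f{1-\alpha/\asat}{\pi(1-q)}\,.
\end{equation}

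For soft $U$ and paths $\bq,\bh$, define
\[D_{\bq,\bh}(s)\equiv\int_0^s\big\{r-R_{\bq}(P_{\bh}(r))\big\}P_{\bh}'(r)\,dr\,,\qquad s\ge0\,.\]

\begin{dfn}
A fixed point $(q,\psi)$ for a soft activation is \emph{stable} if $\psi$ is the only global minimum point of $D_{q,\psi}$ on $[0,\infty)$, and the strict Almeida--Thouless condition holds:
\begin{equation}\label{e:at}
R_q'(q)P_\psi'(\psi)<1\,.
\end{equation}
\end{dfn}

\noindent Let $w\equiv1-\tnh^2$. We have $P_\psi'>0$, and for $s\ge\psi$ we have $1-P_\psi(s)=\E w(Y_s)$ and $P_\psi'(s)=\E w(Y_s)^2\ge(1-P_\psi(s))^2$. So $P_\psi$ is an increasing bijection from $[0,\infty)$ to $[0,1)$. Let $\sigma$ be its inverse, and put
\begin{equation}\label{e:Delta}
\Delta(r)\equiv\int_q^r\big\{\sigma(t)-R_q(t)\big\}\,dt\,,\qquad q\le r<1\,.
\end{equation}
At a fixed point $\Delta(q)=\Delta'(q)=0$, and \eqref{e:at} says that $\Delta''(q)>0$.

\begin{lem}\label{l:left}
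Let $U$ be soft, and let $(q,\psi)$ be a fixed point satisfying \eqref{e:at}. Then $R_q(P_\psi(s))>s$ for $0\le s<\psi$. If moreover $\Delta>0$ on $(q,1)$, then the fixed point is stable.
\end{lem}

\begin{proof}
By Lemma~\ref{l:pde}\ref{l:pde.a}, the process $\Phi''(t,X_t)$ is a martingale on $[0,q]$, so $R_q$ is convex and nondecreasing there. The same holds for $P_\psi$ on $[0,\psi]$. Hence $s-R_q(P_\psi(s))$ is concave on $[0,\psi]$. It vanishes at $\psi$ with positive slope, so it is negative before $\psi$. Thus $D_{q,\psi}$ is strictly decreasing on $[0,\psi]$. For $s>\psi$ we have $D_{q,\psi}(s)-D_{q,\psi}(\psi)=\Delta(P_\psi(s))$.
\end{proof}

\subsection{Proof strategy}
Stability says that the functional increases when a small amount of overlap mass is moved away from $q$. This is only a local condition, since the functional need not be convex in $\zeta$. In Section~\ref{s:min} we show that a constant minimizer which is stable cannot coexist with any other minimizer. So the minimizer cannot jump as $\alpha$ increases, and it remains constant as long as stability persists.

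In Section~\ref{s:stable} we prove stability. We write $2\GG$ as the difference between an entropy of the spins and a relative entropy of the constraints. Along the diffusions \eqref{e:pde}, the first decays at least as fast as $(1-t)^c$ and the second no faster, where
\begin{equation}\label{e:c}
c\equiv\f1{2\ln2}>0.72\,.
\end{equation}
Consequently the single inequality $\GG>0$ controls the whole function $\Delta$. This comparison takes the place of the numerical conditions in \cite{DS,Huang}. Section~\ref{s:conclusion} passes from soft activations to $\one_I$.

\section{Minimizers of the variational formula}\label{s:min}

\noindent In this section $U=e^f$ is a fixed soft activation and $\alpha>0$.

\subsection{Stationarity}
The following is the analogue of the first-order conditions for Parisi measures \cite{Tal06,AC,JT}.

\begin{ppn}\label{p:stationary}
Let $\bq$ be a minimizer, let $\bh\equiv R_{\bq}(\bq)$, and let $\nu$ be the law of $\bh$. Then $\bq=P_{\bh}(\bh)$. Every $s\in\supp\nu$ satisfies $s=R_{\bq}(P_{\bh}(s))$ and is a global minimum point of $D_{\bq,\bh}$.
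\end{ppn}

\begin{proof}
Let $\bp\equiv P_{\bh}(\bh)$, and compare $\bq$ with $\bq+\eps(\bp-\bq)$. Convexity of $S$ and Lemma~\ref{l:pde}\ref{l:pde.b} give
\[0\le\eps\bigg\{S(\bp)-S(\bq)-\f12\int\bh(\bp-\bq)\bigg\}+O(\eps^2)\,.\]
By \eqref{e:dual} this means $S(\bq)\le\ell(\bh)+\f12\int\bh\bq$, so $\bh$ attains the supremum defining $S(\bq)$. For $\phi\in C_c^\infty((0,\infty))$ and small $\eps$ of either sign, $\bh+\eps\phi(\bh)$ is a path. Differentiating at $\eps=0$ gives $\int\phi(\bh)(\bq-\bp)=0$. Since $R_{\bq}$ is strictly increasing, $\bq-\bp$ is a function of $\bh$, so it vanishes where $\bh>0$. Where $\bh=0$, both $\bq$ and $\bp$ vanish. Thus $\bq=\bp$, and so $s=R_{\bq}(P_{\bh}(s))$ on $\supp\nu$.

Next fix $s_0\ge0$. Let $\bh_\eps$ be the path with law $\nu_\eps\equiv(1-\eps)\nu+\eps\delta_{s_0}$, and let $\bq_\eps\equiv P_{\bh_\eps}(\bh_\eps)$. By Lemma~\ref{l:pde}\ref{l:pde.a} we have $P_{\bh_\eps}-P_{\bh}=O(\eps)$ on bounded intervals, and both $\|\bh_\eps-\bh\|$ and $\|\bq_\eps-\bq\|$ are $O(\eps)$. Let
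\[\Lambda(r,s)\equiv rs-\int_0^rR_{\bq}-\int_0^sP_{\bh}\,.\]
Evaluate $S(\bq_\eps)$ and $S(\bq)$ by \eqref{e:dual}, and apply Lemma~\ref{l:pde}\ref{l:pde.b} to both $\ell$ and $V_U$. The minimality of $\bq$ becomes
\[0\le\int\Lambda(P_{\bh_\eps}(s),s)\,\nu_\eps(ds)-\int\Lambda(P_{\bh}(s),s)\,\nu(ds)+O(\eps^2)\,.\]
On $\supp\nu$ the derivative $\partial_r\Lambda(P_{\bh}(s),s)=s-R_{\bq}(P_{\bh}(s))$ vanishes. So replacing $P_{\bh_\eps}$ by $P_{\bh}$ in the first integral costs only $O(\eps^2)$. Differentiating in $s$ shows that $\Lambda(P_{\bh}(s),s)=D_{\bq,\bh}(s)$. We conclude that $D_{\bq,\bh}(s_0)\ge\int D_{\bq,\bh}\,d\nu$ for every $s_0$, which is the last claim.
\end{proof}

\subsection{Uniqueness}
We first show that, among fields $\bh$ of a given mean, the constant field produces the largest mean overlap. Monotonicity arguments of the kind used here go back to Panchenko \cite{Pan05}.

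\begin{lem}\label{l:mean}
For every path $\bh$ we have $\int P_{\bh}(\bh)\le P(\bar h)$, where $\bar h\equiv\int\bh$.
\end{lem}

\begin{proof}
By continuity we may assume that $\bh$ is a step path. Write $\E_y$ for expectation when $Y_0=y$. We claim that, for any step path and any $s$, the function $y\mapsto\E_y\Psi''(s,Y_s)^2$ is largest at $y=0$. The function $\Psi$ is even and convex in space. Its third derivative $\chi$ solves
\[\partial_s\chi+\tfrac12\chi''+\zeta\Psi'\chi'+3\zeta\Psi''\chi=0\,,\]
vanishes at $y=0$, and has terminal value $w'\le0$ on $y\ge0$. By the maximum principle $\chi\le0$ on $y\ge0$. So $\Psi''(s,\cdot)^2$ is even, and nonincreasing on $y\ge0$. The function $\E[\Psi''(s,Y_s)^2\,|\,Y_r=y]$ is even in $y$. Its space derivative again solves a linear parabolic equation with bounded coefficients, vanishes at $y=0$, and is nonpositive on $y\ge0$ at $r=s$. A second use of the maximum principle proves the claim.

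Now let $\Psi_\theta,Y^\theta$ correspond to $\bh_\theta\equiv\bar h+\theta(\bh-\bar h)$, for $0\le\theta\le1$. Apply Lemma~\ref{l:pde}\ref{l:pde.b} with the terminal condition translated by $y$. Since $\bh-\bar h$ has mean zero, we get
\[\f{d}{d\theta}\Psi_\theta(0,y)=-\f12\int_0^T\E_y\Psi_\theta''(s,Y^\theta_s)^2\,\bigg(\int(\bh-\bar h)\one\{\bh_\theta>s\}\bigg)\,ds\,.\]
The inner integral is nonnegative because $\bh$ is nondecreasing. By the claim, $\Psi_1(0,\cdot)-\Psi_0(0,\cdot)$ is smallest at the origin, so $\Psi_1''(0,0)\ge\Psi_0''(0,0)$. By Lemma~\ref{l:pde}\ref{l:pde.d}, with $\gamma=1$, this reads $1-\int P_{\bh}(\bh)\ge1-P(\bar h)$.
\end{proof}

\begin{ppn}\label{p:unique}
Let $(q,\psi)$ be a stable fixed point. If the constant path $q$ is a minimizer, then it is the only one.
\end{ppn}

\begin{proof}
We begin with the differentiability argument of Talagrand \cite{Tal06} and Panchenko \cite{Pan08}. Let $\phi\in C_c^\infty(\R)$. By Theorem~\ref{t:formula}, the function $F(\eps)\equiv\PP(\alpha,e^{f+\eps\phi})$ is a limit of convex functions, and so is convex. If $\bq$ is any minimizer at $\eps=0$, then Lemma~\ref{l:pde}\ref{l:pde.c} gives $F(\eps)\le F(0)+\eps\alpha\E\phi(X_1)+O(\eps^2)$ for $\eps$ of either sign. Hence $F'(0)$ exists and equals $\alpha\E\phi(X_1)$. It follows that \emph{the law of $X_1$ is the same for all minimizers}.

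Let $\bq$ be a minimizer and $\bh\equiv R_{\bq}(\bq)$. The third identity of Lemma~\ref{l:pde}\ref{l:pde.d}, applied to $\bq$ and to $q$, gives
\begin{equation}\label{e:qh}
\int\bq\bh=q\psi\,.
\end{equation}
If $q=0$ this forces $\bq=0$, since $R_{\bq}$ is positive on $(0,1]$. If $q>0$, then $\alpha(\E f'(X_1))^2=R_q(0)>0$ by Lemma~\ref{l:left}. The second identity of Lemma~\ref{l:pde}\ref{l:pde.d} therefore gives $\int\bq=q$. By Proposition~\ref{p:stationary} and Lemma~\ref{l:mean},
\[P(\psi)=q=\int P_{\bh}(\bh)\le P\bigg(\int\bh\bigg)\,,\]
so $\int\bh\ge\psi$. Together with \eqref{e:qh}, this shows that the covariance of $\bq$ and $\bh$ is nonpositive. But $\bh$ is a strictly increasing function of $\bq$. Thus $\bq$ is constant, and equal to $q$.
\end{proof}

\subsection{Continuation in the density}

\begin{ppn}\label{p:continuation}
Suppose that for every $\alpha\in(0,\alpha_0]$ the infimum of $S+\alpha V_U$ over $[0,1)$ is attained at a stable fixed point. Then $\PP(\alpha,U)=\inf_{q<1}\{S(q)+\alpha V_U(q)\}$ for all $\alpha\in(0,\alpha_0]$.
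\end{ppn}

\begin{proof}
Let $A$ be the set of $\alpha\in(0,\alpha_0]$ at which equality holds. Both sides are Lipschitz in $\alpha$, so $A$ is relatively closed. All the fields $\bh$ of Proposition~\ref{p:stationary} take values in $[0,T]$, where $T\equiv\alpha_0\sup|f'|^2$. On this interval $R_{\bq}\circ P_{\bh}$ has derivative $O(\alpha)$, uniformly in the paths. For small $\alpha$ it therefore fixes at most one point, and Proposition~\ref{p:stationary} shows that every minimizer is constant. So $A$ is nonempty, and it remains to show that it is relatively open.

Let $\alpha\in A$, with stable fixed point $(q,\psi)$. Let $\alpha_n\to\alpha$, and let $\bq_n$ be a minimizer at $\alpha_n$, with field $\bh_n$ of law $\nu_n$. By lower semicontinuity every limit point of $\bq_n$ is a minimizer at $\alpha$, so $\bq_n\to q$ by Proposition~\ref{p:unique}. By Lemma~\ref{l:pde}\ref{l:pde.a} we then have $\bh_n\to\psi$ in $L^1$. Moreover, on $[0,T]$,
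\[D_{\bq_n,\bh_n}\to D_{q,\psi}\ \text{ uniformly}\,,\qquad R_{\bq_n}\circ P_{\bh_n}\to R_q\circ P_\psi\ \text{ in }C^1\,.\]
By \eqref{e:at} there is an interval, relatively open in $[0,T]$ and containing $\psi$, on which $R_{\bq_n}\circ P_{\bh_n}$ has slope below one for all large $n$. The points of $\supp\nu_n$ minimize $D_{\bq_n,\bh_n}$, so by stability they eventually lie in this interval. They are also fixed by $R_{\bq_n}\circ P_{\bh_n}$, so there is only one of them. Thus $\bq_n$ is constant and $\alpha_n\in A$ for large $n$.
\end{proof}

\section{Stability from positive entropy}\label{s:stable}

\noindent Let $\one_I\le U\le1$ and $q\in[0,1)$. Let $X$ be Brownian motion up to time $q$, and let it have drift $L_U'(t,X_t)$ on $[q,1)$. For soft $U$ this is the diffusion \eqref{e:pde} of the constant path $q$. In general it is a Doob transform:
\begin{equation}\label{e:doob}
\E\phi(X_t)=\E\big[\phi(B_t)\exp\{L_U(t,B_t)-L_U(q,B_q)\}\big]\,,\qquad q\le t<1\,.
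\end{equation}
By \eqref{e:poly} the drift grows at most linearly, so each moment of $X_t$ is bounded uniformly over $U$, $q$, and $t\le1-\eta$. For $q\le t<1$ we continue to write $R_q(t)\equiv\alpha\E L_U'(t,X_t)^2$, and we define $\Delta$ by \eqref{e:Delta}. It\^o's formula gives
\begin{equation}\label{e:ito}
2\alpha\f{d}{dt}\E L_U(t,X_t)=R_q(t)\,,\qquad R_q'(t)=\alpha\E L_U''(t,X_t)^2\,.
\end{equation}

\subsection{The hard constraint}

\begin{ppn}\label{p:hard}
Let $\alpha\ge0$, and let $(q,\psi)$ be a fixed point for $(\alpha,\one_I)$ with $\GG\equiv\GG(\alpha,q,\psi)\ge0$. Then \eqref{e:at} holds, and for $q<r<1$,
\begin{equation}\label{e:Delta.lbd}
\Delta(r)\ge2\GG\,(1-r)\int_q^r\bigg\{1-\bigg(\f{1-t}{1-q}\bigg)^c\bigg\}\f{dt}{(1-t)^2}\,.
\end{equation}
In particular, if $\GG>0$ then $\Delta>0$ on $(q,1)$ and $\liminf_{r\uparrow1}\Delta(r)\ge2\GG$.
\end{ppn}

\begin{proof}
Let $\ent(y)\equiv\ln(2\ch y)-y\tnh y$, the entropy of a spin in field $y$. For $q\le t<1$ define
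\[H(t)\equiv2\E\ent(Y_{\sigma(t)})\,,\qquad K(t)\equiv\alpha\E\big[-2L(t,X_t)-(1-t)L'(t,X_t)^2\big]\,.\]
By gaussian integration by parts and the fixed point equations,
\[H(q)=2\E\ln(2\ch(\psi^{1/2}z))-2\psi(1-q)\,,\qquad K(q)=-2\alpha V(q)-\psi(1-q)\,,\]
so $H(q)-K(q)=2\GG$. After time $\psi$ the process $Y$ has drift $\tnh Y$, and $\f12\ent''+\tnh\cdot\,\ent'=-w/2$. Recalling that $\E w(Y_{\sigma(t)})=1-t$, and using \eqref{e:ito}, we find
\begin{equation}\label{e:HK}
H'(t)=-(1-t)\sigma'(t)\,,\qquad K'(t)=-(1-t)R_q'(t)\,.
\end{equation}
Lemma~\ref{l:spin} below gives
\begin{equation}\label{e:rate.H}
(1-t)^2\sigma'(t)=\f{(\E w(Y_{\sigma(t)}))^2}{\E w(Y_{\sigma(t)})^2}\ge cH(t)\,.
\end{equation}
Next apply Lemma~\ref{l:gauss} to the interval $(I-X_t)/(1-t)^{1/2}$. By \eqref{e:cumulants} and \eqref{e:ito} it gives
\begin{equation}\label{e:rate.K}
0\le(1-t)^2R_q'(t)\le0.72\,K(t)\,.
\end{equation}
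Since $K(q)\le H(q)$, $H(q)>0$, and $0.72<c$, we get $R_q'(q)<\sigma'(q)$. This is \eqref{e:at}.

By \eqref{e:HK}--\eqref{e:rate.K}, the ratio $H(t)/(1-t)^c$ is nonincreasing and $K(t)/(1-t)^c$ is nondecreasing. Hence
\[W(t)\equiv\int_q^t(1-u)\Delta''(u)\,du=\big\{H(q)-H(t)\big\}-\big\{K(q)-K(t)\big\}\ge2\GG\bigg\{1-\bigg(\f{1-t}{1-q}\bigg)^c\bigg\}\,.\]
Since $\Delta(q)=\Delta'(q)=0$, Taylor's formula and integration by parts give
\[\Delta(r)=\int_q^r\f{r-t}{1-t}\,W'(t)\,dt=(1-r)\int_q^r\f{W(t)}{(1-t)^2}\,dt\,,\]
and \eqref{e:Delta.lbd} follows.
\end{proof}

\subsection{Soft constraints}

\begin{ppn}\label{p:soft}
For each $\alpha_0<\asat$ there exists $\eps>0$ with the following property. If $U$ is soft and $\E(U-\one_I)(z)\le\eps$, then $\PP(\alpha,U)=\inf_{q<1}\{S(q)+\alpha V_U(q)\}$ for all $0<\alpha\le\alpha_0$.
\end{ppn}

\begin{proof}
The function $S+\alpha V_U$ is at most $\ln2$ at $q=0$. By \eqref{e:coercive} its infimum over $[0,1)$ is attained in a compact subset that does not depend on $U$ or on $\alpha\le\alpha_0$. By Proposition~\ref{p:continuation} it suffices to show that the resulting fixed points are stable when $\eps$ is small. Suppose not. Then there are unstable fixed points $(q_n,\psi_n)$ for $(\alpha_n,U_n)$ such that $U_n\to\one_I$ almost everywhere and $(\alpha_n,q_n,\psi_n)\to(\alpha,q,\psi)$, with $q<1$ and $0\le\alpha\le\alpha_0$. We mark the corresponding objects by $n$. Unmarked objects refer to $(\alpha,q,\psi)$ and $\one_I$.

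By dominated convergence, $L_n$ and its space derivatives converge locally uniformly on $[0,1)\times\R$. If $q_n\le t_n\to t<1$, the densities in \eqref{e:doob} converge almost surely, and hence in $L^1$ by Scheff\'e's lemma. With \eqref{e:poly} and the uniform moment bounds, this gives
\[R_n(t_n)\to R_q(t)\,,\qquad R_n'(t_n)\to R_q'(t)\,,\qquad\E L_n(t_n,X^n_{t_n})\to\E L(t,X_t)\,.\]
Also $\sigma_n\to\sigma$ in $C^1$ on compact subsets of $[0,1)$, by Lemma~\ref{l:pde}\ref{l:pde.a}. In particular $(q,\psi)$ is a fixed point for $(\alpha,\one_I)$. It has $\GG>0$ by \eqref{e:coercive}, so Proposition~\ref{p:hard} applies. It follows that \eqref{e:at} holds at $(q_n,\psi_n)$ for large $n$. By Lemma~\ref{l:left} there must then be $r_n\in(q_n,1)$ with $\Delta_n(r_n)\le0$, and we may assume $r_n\to r\in[q,1]$.

If $r=q$, then $\Delta_n''(t_n)\le0$ for some $t_n\in(q_n,r_n)$, contradicting $\Delta''(q)>0$. If $q<r<1$, then $\Delta(r)\le0$, again a contradiction. Suppose $r=1$, and fix $t\in(q,1)$. Using $\sigma_n\ge0$, then \eqref{e:ito} and $L_n\le0$, we have for large $n$ that
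\[0\ge\Delta_n(r_n)\ge\Delta_n(t)-\int_t^{r_n}R_n\ge\Delta_n(t)+2\alpha_n\E L_n(t,X^n_t)\,.\]
So $\Delta(t)\le-2\alpha\E L(t,X_t)$ for all $t\in(q,1)$. This contradicts Proposition~\ref{p:hard} once we show that $\E L(t,X_t)\to0$ as $t\uparrow1$.

To see this, note that $m_t\equiv\exp L(t,B_t)$ is a martingale in $[0,1]$ converging to $\one_I(B_1)$. By \eqref{e:doob},
\[-\E L(t,X_t)=\E\bigg[\f{\E(-m_t\ln m_t\,|\,B_q)}{m_q}\bigg]\,.\]
The ratio tends to zero by bounded convergence. By Jensen's inequality it is at most $-\ln m_q$, which is integrable. Dominated convergence finishes the proof.
\end{proof}

\section{Conclusion}\label{s:conclusion}

\begin{proof}[Proof of Proposition~\ref{p:gardner}]
We saw in Section~\ref{s:formula} that $0<\asat<\infty$. Write $G\equiv S+\alpha V$ on $[0,1)$. We first show that $G''(q)>0$ at every critical point with $G(q)\ge0$. By \eqref{e:cumulants} we have $-L''\le1/(1-q)$ at time $q$, so
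\[\partial_qR(q,\alpha)=\alpha\E\big[(L'')^2-2L''(L')^2\big](q,q^{1/2}z)\le R_q'(q)+\f{2\psi}{1-q}<\f1{P_\psi'(\psi)}+\f{2\psi}{1-q}\le\f1{P'(\psi)}\,.\]
The last two steps are Proposition~\ref{p:hard} and Lemma~\ref{l:stein}. By \eqref{e:rs.deriv} this gives $G''(q)>0$. Such a $q$ must be the only critical point. Otherwise, the nearest other one would have $G>0$ and $G''\le0$. Thus \emph{a critical point with $G\ge0$ is unique, and is the global minimum of $G$}.

For $\alpha>\asat$ we have $\inf G<0$, so every fixed point has $\GG<0$. For $\alpha<\asat$, \eqref{e:coercive} shows that the infimum is attained and positive, which gives the unique fixed point.

Now let $\alpha\uparrow\asat$. Condition \eqref{e:at} can be written as
\[\alpha\E\big[(1-q)^2L''(q,q^{1/2}z)^2\big]<\f{(\E w(\psi^{1/2}z))^2}{\E w(\psi^{1/2}z)^2}\,.\]
Suppose $q\to1$ along a subsequence. Then $\psi\to\infty$, and the right-hand side is $O(\psi^{-1/2})$. On the event $z\notin I$ the variance in \eqref{e:cumulants} tends to zero, so the left-hand side has lower limit at least $\asat\oP(z\notin I)>0$. This is impossible. So the fixed points converge along a subsequence to a fixed point at $\asat$ with $G\ge0$. If its value were positive, this strict local minimum would persist with a positive value for some $\alpha>\asat$, which we have excluded. Hence $\GG_\star(\asat)=0$. Finally, $\GG_\star$ is strictly decreasing on $(0,\asat]$ because the infimum is attained and $V<0$.
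\end{proof}

\noindent To make the constraints hard we use the following extension of an estimate of Talagrand \cite{Tal99}. For a row $g$ of the disorder, write $g(J)\equiv N^{-1/2}\sum_ig_iJ_i$.

\begin{thm}[{\cite[Theorem~1.5]{NS}}]\label{t:addone}
Let $a<b$ and let $\delta>0$ be small. There is a constant $C$, depending only on $a,b,\delta$ and the subgaussian constant, such that for all $A\subseteq\{-1,+1\}^N$ with $|A|\ge e^{N\delta}$ and all $C\le x\le N^{1/3}/C$,
\[\oP\bigg(\f{|\{J\in A:g(J)\in[a,b]\}|}{|A|}<e^{-x}\bigg)\le e^{-x/C}\,.\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{t:interval}]
Let $M\equiv\lfloor N\alpha\rfloor$ and $Z(U)\equiv Z_{M,N}(U)$. For soft $U$, the third derivative of $\ln Z(U)$ in a single entry $g_{\mu,i}$ is uniformly $O(N^{-3/2})$. By Lindeberg's method, replacing all entries by gaussians changes $\E\ln Z(U)$ by $O(N^{1/2})$. Resampling a row changes $\ln Z(U)$ by $O(1)$, so its variance is $O(N)$ by the Efron--Stein inequality. With Theorem~\ref{t:formula} this gives, under any subgaussian disorder,
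\begin{equation}\label{e:soft.limit}
N^{-1}\ln Z(U)\to\PP(\alpha,U)\quad\text{in probability.}
\end{equation}
Choose soft activations $U_n$ equal to $e^{-n}$ at distance at least $1/n$ from $I$. Then $V_{U_n}\ge V$, and $V_{U_n}(q)\to V(q)$ for each $q<1$.

If $\alpha>\asat$, there are $q$ and $n$ with $\PP(\alpha,U_n)\le S(q)+\alpha V_{U_n}(q)<0$. Then $Z\le Z(U_n)<1$ with high probability, and so $Z=0$.

Now let $\alpha<\asat$. By Proposition~\ref{p:soft} we have $\PP(\alpha,U_n)\to\GG_\star(\alpha)$. Fix a small $\delta\in(0,\GG_\star(\alpha)/2)$. As in \cite{TalBook,NS} we truncate the logarithm, setting $\ln_\delta x\equiv\max\{\ln x,2N\delta\}$. Since $Z\le Z(U_n)$, by \eqref{e:soft.limit} and Markov's inequality it suffices to prove
\begin{equation}\label{e:harden}
\lim_{n\uparrow\infty}\limsup_{N\uparrow\infty}\f1N\E\big[\ln_\delta Z(U_n)-\ln_\delta Z\big]=0\,.
\end{equation}
Replace $U_n$ by $\one_I$ in one constraint at a time. Consider one step, with row $g$, and let $d$ be the resulting decrease in $\ln_\delta$ of the partition function. Condition on the other rows. Let $\omega(J)\in[0,1]$ be the product of their factors, and let $\Omega\equiv\sum_J\omega(J)$. If $\Omega\le e^{2N\delta}$ then $d=0$. Otherwise let $p_n$ and $p$ be the averages of $U_n(g(J))$ and $\one_I(g(J))$ under $\omega/\Omega$, so that
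\[0\le d\le\min\{\ln(p_n/p),N\}\le\min\{\ln(1/p),N\}\equiv\Theta\,.\]

The measure $\omega/\Omega$ is a mixture of the uniform measures on the sets $A_u\equiv\{\omega>u\}$, for $0<u<1$, with weights $|A_u|\,du/\Omega$. The sets of size below $e^{N\delta}$ have total weight at most $e^{-N\delta}\le1/4$ for large $N$. Suppose $p<e^{-x}/2$. Then the sets in which at least a fraction $e^{-x}$ of the points satisfy $g(J)\in I$ have total weight below $1/2$. So the sets of size at least $e^{N\delta}$ in which this fraction is below $e^{-x}$ have total weight at least $1/4$. By Markov's inequality and Theorem~\ref{t:addone}, with $[a,b]\subseteq I$,
\[\oP(p<e^{-x}/2)\le4e^{-x/C}\qquad\text{for }C\le x\le N^{1/3}/C\,.\]
Hence $\E\Theta^2\le C'$, with $C'$ independent of $n$, $N$, and the conditioning. By the Berry--Esseen theorem, applied to each $g(J)$, we have $\E(p_n-p)\le e^{-n}+1/n+O(N^{-1/2})$. Fix $\eta\in(0,1)$ and split according to whether $p\ge\eta$. For large $N$ we obtain
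\[\E d\le\f{e^{-n}+1/n+O(N^{-1/2})}{\eta}+\f{C'}{\ln(1/\eta)}\,.\]
Sum over the $M$ steps and divide by $N$. Letting $N\uparrow\infty$, then $n\uparrow\infty$, then $\eta\downarrow0$ proves \eqref{e:harden}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:lowtemp}]
Take $\eps$ from Proposition~\ref{p:soft} with $\alpha_0=\alpha$, and suppose $e^{-\beta}<\eps$. Choose soft $U_n\ge e^{-\beta}$ equal to $e^{-\beta}$ at distance at least $1/n$ from $I$. The proposition applies to $U_n$ for large $n$. The logarithm is $e^\beta$-Lipschitz on $[e^{-\beta},1]$, so $|V_{U_n}-V_{U_\beta}|\le e^\beta/n$ on $[0,1)$. For the same reason, replacing the constraints one at a time gives $|\E\ln Z(U_n)-\E\ln Z(U_\beta)|\le Me^\beta(1/n+O(N^{-1/2}))$. Let $N\uparrow\infty$ and then $n\uparrow\infty$. Concentration follows as before from the Efron--Stein inequality.
\end{proof}

\section{Estimates for special functions}\label{s:special}

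\noindent Recall that $w=1-\tnh^2$ and $\ent(y)=\ln(2\ch y)-y\tnh y$. Write $\varphi$ for the standard gaussian density.

\begin{lem}\label{l:spin}
Let $Y$ be Brownian motion up to time $\psi$, with drift $\tnh Y$ afterwards. For all $s\ge\psi$,
\[(\E w(Y_s))^2\ge\f{\E w(Y_s)^2\cdot\E\ent(Y_s)}{\ln2}\,.\]
\end{lem}

\begin{proof}
Let $\chi\equiv2w-w^2-\ent/\ln2$. By the arithmetic--geometric mean inequality it suffices to show $\E\chi(Y_s)\ge0$, and by continuity we may take $s>\psi$. The density of $Y_s$ is proportional to
\[\ch(y)\,\E\bigg[\f1{\ch(\psi^{1/2}z)}\,\varphi\bigg(\f{y-\psi^{1/2}z}{(s-\psi)^{1/2}}\bigg)\bigg]\,.\]
The expectation is even and log-concave in $y$, by Pr\'ekopa's theorem, so it is a mixture of indicators of intervals $[-b,b]$. Thus it suffices to show $\int_0^b\chi\ch\ge0$ for all $b>0$.

With $x=\tnh(y)^2$, the Taylor series of the binary entropy gives
\[\f{\chi(y)}{x^2}=\f1{\ln2}\sum_{k\ge1}\f{x^{k-2}}{2k(2k-1)}-1\,.\]
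This is convex on $(0,1]$, is positive near $x=0$, and vanishes at $x=1$. So on $y>0$ the function $\chi$ changes sign at most once, from positive to negative, and we need only check $b=\infty$. We have $\int_0^\infty w\ch=\pi/2$ and $\int_0^\infty w^2\ch=\pi/4$. Since $\ent'(y)=-yw(y)$, two integrations by parts give $\int_0^\infty\ent\ch=\int_0^\infty1/\ch=\pi/2$. Therefore
\[\int_0^\infty\chi\ch=\f\pi2\bigg(\f32-\f1{\ln2}\bigg)>0\,.\qedhere\]
\end{proof}

\begin{lem}\label{l:gauss}
Let $A\ne\R$ be an interval with nonempty interior. Let $v$ be the variance of $z$ given $z\in A$, and let
\[k\equiv-2\ln\oP(z\in A)-\E(z\,|\,z\in A)^2\,.\]
Then $(1-v)^2\le0.72\,k$. If $A$ is a half-line, then $(1-v)^2\le2k/3$.
\end{lem}

\noindent Only the half-line case is needed for Theorem~\ref{t:main}. For symmetric $A$ the inequality is a form of the condition that zero overlap be a local maximum in the second moment calculation of \cite{APZ,ALS}.

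\begin{proof}
Write $u\equiv1-v$.

\smallskip\noindent\emph{Half-lines.} By reflection take $A=[\xi,\infty)$, and let primes denote derivatives in $\xi$. Let $e\equiv\varphi(\xi)/\oP(z\ge\xi)$ be the conditional mean, and let $\mu\equiv e-\xi>0$. Then $e'=e\mu=u\in(0,1)$ and $\mu'=-v$. It follows that
\[k'=\f{2uv}\mu\,,\qquad u'=\f{\rho v}\mu\,,\qquad(u^2)'=\rho k'\,,\qquad\text{where }\rho\equiv\f{u(\mu^2-v)}v\,.\]
Both $u$ and $k$ vanish as $\xi\to-\infty$, so it suffices to prove $\rho<2/3$. Clearly $\rho\to0$ as $\xi\to-\infty$. As $\xi\to\infty$, the conditional law of $\xi(z-\xi)$ tends, with its moments, to the standard exponential law. So $\mu^2/v\to1$, and again $\rho\to0$. It remains to consider critical points of $\rho$. We have $\rho'=u'(\mu^2/v^2-1)-2u\mu$, so $\rho'=0$ means $\rho(\mu^2-v^2)=2uv\mu^2$. Substituting $\mu^2=v(u+\rho)/u$ turns this into
\[\rho^2-(2u-3u^2)\rho-2u^2(1-u)=0\,.\]
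The left-hand side is increasing in $\rho\ge1/6$. At $\rho=2/3$ it equals
\[\f49-\f{4u}3+2u^3\ge\f{12-8\cdot2^{1/2}}{27}>0\,.\]
Thus $\rho<2/3$ at every critical point, and hence everywhere.

\smallskip\noindent\emph{Reduction to symmetric intervals.} By reflection take $A=[-b-\theta,b-\theta]$ with $\theta\ge0$. Let $X$ be $z+\theta$ conditioned on $[-b,b]$. Let $m$ be its mean and $d_\pm$ its density at $\pm b$. Put $r_\pm\equiv b\mp m$ and $a_\pm\equiv d_\pm(r_\pm^2-v)$. Gaussian integration by parts against $1$, $X-m$, and $(X-m)^2-v$ gives
\[\theta-m=d_+-d_-\,,\qquad u=d_+r_++d_-r_->0\,,\qquad\partial_\theta v=\E(X-m)^3=a_--a_+\,.\]
Direct differentiation gives $\partial_\theta m=v$, $\partial_bm=d_+r_+-d_-r_-$, and $\partial_bv=a_++a_-$. The derivatives of $\ln\oP(z\in A)$ in $\theta$ and $b$ are $m-\theta$ and $d_++d_-$. Combining these,
\[\partial_\theta k=2(d_+-d_-)v\,,\qquad\partial_bk=-2(d_++d_-)v-8bd_+d_-<0\,,\]
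and therefore
\[\partial_\theta k\,\partial_bv-\partial_bk\,\partial_\theta v=8bd_+d_-(2mv+\partial_\theta v)=8bd_+d_-\,\partial_\theta\E X^2\,.\]
The density of $|X|$ is proportional to $\ch(\theta x)\varphi(x)$, so $\partial_\theta\E X^2=\Cov(X^2,|X|\tnh(\theta|X|))\ge0$. For each $\theta$, the function $k$ decreases from $\infty$ to $0$ as $b$ increases. So each level set of $k$ is a curve $b=b(\theta)$, defined for all $\theta\ge0$, and the last display shows that $v$ is nondecreasing along it. For given $k$, then, $u$ is largest at $\theta=0$.

\smallskip\noindent\emph{Symmetric intervals.} Let $A=[-b,b]$ and $p\equiv\oP(z\in A)$. Then $k=-2\ln p$ and $u=2b\varphi(b)/p$, so that
\begin{equation}\label{e:series}
\f1u=\sum_{j\ge0}\f{b^{2j}}{(2j+1)!!}\,.
\end{equation}
Let a dot denote $b\,d/db$. Put $y\equiv b^2-v>0$, $\rho\equiv uy$, and $n\equiv2b^2-y(y+u)$. Then
\[\dot k=-2u\,,\qquad\dot u=-\rho\,,\qquad\dot y=2b^2-\rho\,,\qquad\dot\rho=un\,.\]
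At a zero of $n$ we have $\dot n=-2y(y^2-y-u)$ and $y^2=(2-u)y+2(1-u)$. The latter implies $y>2-u$, so $b^2>1$, and then $u<3/4$ by \eqref{e:series}. Hence
\[y^2-y-u=(1-u)y+2-3u>u^2-6u+4>0\,.\]
So $\dot n<0$ at every zero of $n$, and $\dot\rho$ changes sign at most once, from positive to negative.

Now take $b_0^2=15/8$. The series \eqref{e:series} is $1+0.625+0.23437\ldots+0.06277\ldots+\cdots=1.9378\ldots$, and $2b_0\varphi(b_0)<0.428$. Thus at $b_0$ we have
\[0.516<u<0.517\,,\qquad1.391<y<1.392\,,\qquad p<0.83\,,\qquad k>0.372\,.\]
These give $n(b_0)>0$, $\rho_0\equiv\rho(b_0)<0.72$, and $yk>u$ at $b_0$. Let $F\equiv\rho_0k-u^2$, so that $F(b_0)>0$ and $\dot F=2u(\rho-\rho_0)$. Then $F$ decreases on $(0,b_0)$. After $b_0$ it first increases, and it changes direction at most once. Since $F\to0$ as $b\to\infty$, we conclude that $F\ge0$ everywhere.
\end{proof}

\begin{lem}\label{l:stein}
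For $\psi\ge0$ and $Y=\psi^{1/2}z$, we have
\[P'(\psi)\bigg\{\f1{\E w(Y)^2}+\f{2\psi}{\E w(Y)}\bigg\}\le1\,.\]
\end{lem}

\begin{proof}
There is equality at $\psi=0$, so let $\psi>0$. Let $\hat\E$ be expectation under the density $\hat p(y)\propto w(y)\exp(-y^2/(2\psi))$. We can differentiate $P=1-\E w(Y)$ either through $Y$ or through its density. The two results are
\[\f{P'(\psi)}{\E w(Y)^2}=\f{\hat\E[Y\tnh Y]}{\psi\,\hat\E w(Y)}\,,\qquad\f{2\psi P'(\psi)}{\E w(Y)}=1-\f{\hat\E Y^2}\psi\,.\]
So we must show $\hat\E[Y\tnh Y]\le\hat\E Y^2\cdot\hat\E w(Y)$. Consider the Stein kernel
\[\tau(y)\equiv\f1{\hat p(y)}\int_{|y|}^\infty x\hat p(x)\,dx=\int_0^\infty\f{\hat p((y^2+2a)^{1/2})}{\hat p(y)}\,da\,.\]
Since $\tnh(y)/y$ decreases on $y>0$, the function $x\mapsto\ln\hat p(x^{1/2})$ is convex. Hence $\tau$ is nondecreasing in $|y|$, while $w$ is nonincreasing in $|y|$. Integration by parts and Chebyshev's association inequality give
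\[\hat\E[Y\tnh Y]=\hat\E[\tau(Y)w(Y)]\le\hat\E\tau(Y)\cdot\hat\E w(Y)=\hat\E Y^2\cdot\hat\E w(Y)\,.\qedhere\]
\end{proof}

\begin{thebibliography}{BNSX22}

\bibitem[AC15]{AC} A.~Auffinger and W.-K.~Chen. On properties of Parisi measures. \emph{Probab.\ Theory Related Fields}, 161, 2015.

\bibitem[ALS21]{ALS} E.~Abbe, S.~Li, and A.~Sly. Proof of the contiguity conjecture and lognormal limit for the symmetric perceptron. In \emph{Proc.\ 62nd FOCS}, pages 327--338, 2021.

\bibitem[APZ19]{APZ} B.~Aubin, W.~Perkins, and L.~Zdeborov\'a. Storage capacity in symmetric binary perceptrons. \emph{J.\ Phys.\ A}, 52:294003, 2019.

\bibitem[BNSX22]{BNSX} E.~Bolthausen, S.~Nakajima, N.~Sun, and C.~Xu. Gardner formula for Ising perceptron models at small densities. In \emph{Proc.\ 35th COLT}, pages 1787--1911, 2022.

\bibitem[CIM26]{CIM} H.-B.~Chen, V.~Issa, and J.-C.~Mourrat. Free energy of non-convex multi-species spin glasses with centered Ising spins. arXiv:2606.16636, 2026.

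\bibitem[CM26]{CM} H.-B.~Chen and J.-C.~Mourrat. On Hamilton--Jacobi equations and perceptron models. arXiv:2611.20870, 2026.

\bibitem[DS18]{DS} J.~Ding and N.~Sun. Capacity lower bound for the Ising perceptron. arXiv:1809.07742, 2018; \emph{Probab.\ Theory Related Fields}, 2025.

\bibitem[GD88]{GD} E.~Gardner and B.~Derrida. Optimal storage properties of neural network models. \emph{J.\ Phys.\ A}, 21:271--284, 1988.

\bibitem[Hua24]{Huang} B.~Huang. Capacity threshold for the Ising perceptron. In \emph{Proc.\ 65th FOCS}, pages 1126--1136, 2024.

\bibitem[JT17]{JT} A.~Jagannath and I.~Tobasco. Some properties of the phase diagram for mixed $p$-spin glasses. \emph{Probab.\ Theory Related Fields}, 167, 2017.

\bibitem[KM89]{KM} W.~Krauth and M.~M\'ezard. Storage capacity of memory networks with binary couplings. \emph{J.\ Physique}, 50:3057--3066, 1989.

\bibitem[KR98]{KR} J.~H.~Kim and J.~R.~Roche. Covering cubes by random half cubes, with applications to binary neural networks. \emph{J.\ Comput.\ System Sci.}, 56, 1998.

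\bibitem[Nak25]{Nak} S.~Nakajima. Uniqueness of replica-symmetric saddle point for Ising perceptron. arXiv:2512.23195, 2025.

\bibitem[NS23]{NS} S.~Nakajima and N.~Sun. Sharp threshold sequence and universality for Ising perceptron models. In \emph{Proc.\ 34th SODA}, pages 638--674, 2023. Numbering as in arXiv:2204.03469.

\bibitem[Ope26]{OAI} OpenAI. The free energy of the Ising random perceptron. Preprint, September 24, 2026, \texttt{github.com/openai/math}.

\bibitem[Pan05]{Pan05} D.~Panchenko. A question about the Parisi functional. \emph{Electron.\ Commun.\ Probab.}, 10, 2005.

\bibitem[Pan08]{Pan08} D.~Panchenko. On differentiability of the Parisi formula. \emph{Electron.\ Commun.\ Probab.}, 13, 2008.

\bibitem[PX21]{PX} W.~Perkins and C.~Xu. Frozen 1-RSB structure of the symmetric Ising perceptron. In \emph{Proc.\ 53rd STOC}, 2021.

\bibitem[Shm26]{Shmalo} Y.~Shmalo. The storage capacity of the Ising perceptron: verification of the outstanding numerical conditions. arXiv:2607.11010, 2026.

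\bibitem[Tal99]{Tal99} M.~Talagrand. Intersecting random half cubes. \emph{Random Structures Algorithms}, 15, 1999; Self-averaging and the space of interactions in neural networks. \emph{Ibid.}, 14, 1999.

\bibitem[Tal00]{Tal00} M.~Talagrand. Intersecting random half-spaces: toward the Gardner--Derrida formula. \emph{Ann.\ Probab.}, 28, 2000.

\bibitem[Tal06]{Tal06} M.~Talagrand. Parisi measures. \emph{J.\ Funct.\ Anal.}, 231, 2006.

\bibitem[Tal11]{TalBook} M.~Talagrand. \emph{Mean Field Models for Spin Glasses, Volume II}. Springer, 2011.

\bibitem[Xu21]{Xu} C.~Xu. Sharp threshold for the Ising perceptron model. \emph{Ann.\ Probab.}, 49, 2021.

\end{thebibliography}

\end{document}
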